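# The generating graph of a finite group is connected, with bounded diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the non-isolated vertices of the generating graph of a finite group form a connected graph. More generally, we prove the swap conjecture for finite groups. We also show that the diameter of the generating graph is bounded by an absolute constant.

## 1. Introduction

In the generating graph of a group $G$, two elements are adjacent if they generate $G$. Let $\Gamma^+(G)$ be the subgraph on the non-isolated vertices. Its connectivity and diameter are the model for the study of related graphs, such as the non-commuting, non-generating graph of Cameron, Freedman and Roney-Dougal [CFR]. It has been conjectured for over a decade that $\Gamma^+(G)$ is connected for every finite group; see [Ha, Conjecture 2.37] and [LN, Conjecture 1].

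The *swap graph* $\Sigma_d(G)$ has the generating $d$-tuples of $G$ as vertices, two being adjacent if they differ in one entry. Tennant and Turner [TT] conjectured that it is connected. This fails for some infinite groups and has remained open for finite groups.

The best previous results are as follows.

- $\Gamma^+(G)$ is connected for soluble $G$ [CL1], with diameter at most 3 [Lu1].
- It is connected for direct powers of simple groups [CL2].
- It has diameter at most 2 if every proper quotient of $G$ is cyclic [BGH].
- Lucchini and Nemmi [LN] proved connectivity for sufficiently large almost simple groups, and reduced the conjecture to groups with trivial soluble radical.
- $\Sigma_d(G)$ is connected if $G$ is soluble [DSL], or if $d$ exceeds the minimal number $d(G)$ of generators (see [AL]).

**Theorem 1.** *For every finite group $G$ and every $d\ge d(G)$, the graph $\Sigma_d(G)$ is connected. In particular, $\Gamma^+(G)$ is connected for every finite 2-generated group $G$.*

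**Theorem 2.** *There is an absolute constant $C$ such that $\Sigma_2(G)$ and $\Gamma^+(G)$ have diameter at most $C$ for every finite 2-generated group $G$.*

By compactness, Theorem 2 also holds for 2-generated profinite groups, with topological generation. We do not compute $C$. Both proofs use the classification of finite simple groups.

**A conflict with the literature.** Theorem 2 contradicts [CL2, Theorem 1.3], as quoted in [CFR] and [Lu2], which asserts that the diameter is unbounded for direct powers of $\mathrm{SL}_2(2^p)$. It therefore also contradicts the disconnected profinite example deduced from that assertion in [Lu2]. I have not examined the proof in [CL2] and do not locate the error. Section 7 checks directly that these graphs have diameter at most 250 for large $p$. Theorem 1 is independent of this issue.

The reduction to crown-based powers and the use of wreath products follow [CL2] and [LN]. The main new ingredients are invariant conjugacy classes in cosets of simple groups (§4), a connectivity theorem for all non-abelian socles (§5), and a routing argument that lifts paths with prescribed ends (§6).

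## 2. Reduction

We may assume $d\ge2$. The assertions about $\Gamma^+$ follow from those about $\Sigma_2$. Paths may repeat vertices. A path has *type* $(i_1,i_2,\dots)$ if its $j$th step changes at most entry $i_j$.

Conjugating a generating tuple by one of its entries is a sequence of swaps. Hence each component of $\Sigma_d(G)$ is invariant under conjugation by $G$.

Let $L$ be a finite group with trivial Frattini subgroup and a unique minimal normal subgroup $N$. Put $Q=L/N$ and
$$L_k=\{(l_1,\dots,l_k)\in L^k: l_1N=\dots=l_kN\}.$$
Throughout, $T$ is a non-abelian finite simple group. We use the following results; others are stated where they are needed.

- **(Q1)** (Gaschütz; see [CL1, Lemma 6].) If $U\trianglelefteq G$ and $d\ge d(G)$, then $\Sigma_d(G)\to\Sigma_d(G/U)$ is onto. Every path lifts, with the same type, from any lift of its first vertex.
- **(Q2)** ([BE, Lemma 1.3.6], [DL, Proposition 11].) If $G\neq1$ and $\Phi(G)=1$, there are $1\ne U\trianglelefteq G$ and an epimorphism $G\to L_k$, for some $L$ and $k$, mapping $U$ isomorphically onto $N^k$. No proper subgroup of $G$ maps onto both $G/U$ and $L_k$.
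- **(Q3)** [BGH] If every proper quotient of a finite group $H$ is cyclic and $x,x'\in H\setminus\{1\}$, then $H=\langle x,y\rangle=\langle x',y\rangle$ for some $y$.
- **(Q4)** [DVL1, MQR] Independent uniform elements of any two cosets of $T$ in $\operatorname{Aut}T$ generate a group containing $T$ with probability at least $53/90$.
- **(Q5)** [Ro] Every automorphism of an insoluble finite group fixes a non-identity element.

Suppose $d(L)\le d$. Let $\delta$ be maximal with $d(L_\delta)\le d$, and put $\hat L=L_\delta$. The *fibre* over $\mathbf a=(\bar a_1,\dots,\bar a_d)\in\Sigma_d(Q)$ is its preimage in $\Sigma_d(\hat L)$.

**Proposition A.** *For some $\mathbf a$, any two tuples in the fibre over $\mathbf a$ are joined by swaps within the fibre and conjugations by elements of $N^\delta$.*

**Proposition B.** *Let $d=2$. There are absolute constants $\ell$ (even) and $M_0$ with the following property. If $N$ is abelian or $|N|>M_0$, then every path in $\Sigma_2(Q)$ of length $\ell$ and type $(1,2,1,2,\dots)$ lifts to a path of that type in $\Sigma_2(\hat L)$, with any prescribed lifts of both ends.*

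*Proof of Theorem 1.* Use induction on $|G|$. Every lift of a generating tuple of $G/\Phi(G)$ generates $G$, so we may assume $\Phi(G)=1$ and apply (Q2).

A generating tuple of $G$ is then the same thing as a pair of generating tuples of $G/U$ and $L_k$ with the same image in $Q$. Moreover, generating tuples of $L_k$ lift to $\hat L$.

Fix a generating tuple $\mathbf b$ of $G/U$ over the tuple $\mathbf a$ of Proposition A. By induction and (Q1), every generating tuple of $G$ is joined to one over $\mathbf b$. By Proposition A, those over $\mathbf b$ are joined by swaps and $U$-conjugations. ∎

*Proof of Theorem 2.* Let $D(G)$ be the least even $D\ge\ell$ such that any two generating pairs are joined by a path of length $D$ and type $(1,2,1,2,\dots)$. Clearly $D(G)=D(G/\Phi(G))$.

Call $L$ *exceptional* if $N$ is non-abelian and $|N|\le M_0$. There are finitely many such $L$. In the situation of (Q2), Proposition B gives $D(G)\le D(G/U)$ unless $L$ is exceptional.

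Suppose $L$ is exceptional. Then $|\hat L|$ is bounded, so pairs over $\mathbf b$ are joined by boundedly many swaps and $U$-conjugations. Conjugating a generating pair $(x,y)$ by $x$, by $y$, or by an element of $C_U(x)$ takes one swap. By (Q5), the conjugates of $C_U(x)$ generate $U$. Since $|\operatorname{Aut}U|$ is bounded, every element of $U$ is a word of bounded length in $x$, $y$ and $C_U(x)$. Thus each $U$-conjugation takes boundedly many swaps, and $D(G)$ is bounded in terms of $D(G/U)$.

Each exceptional step from $G$ to $G/U$ reduces the number of epimorphisms onto exceptional groups. This number is at most $\sum|L|^2$, summed over exceptional $L$. So there are boundedly many exceptional steps. ∎

Let $K$ be the group of automorphisms of $\hat L$ that normalise $N^\delta$ and act trivially on $Q$. We shall see that $K$ is transitive, hence regular, on every fibre.

For Proposition B, take any lift of the given path, and extend it indefinitely by stationary steps of alternating type. Let $h_j$ be the entry held fixed at step $j$, and put $Y_j=C_K(h_j)$. If $y_j\in Y_j$ for all $j$, then applying $y_j\cdots y_1$ to the $j$th vertex gives another lift with the same start. It therefore suffices to prove
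$$K=Y_1Y_2\cdots Y_\ell.\tag{1}$$

## 3. Abelian socle

Write $N=V$, $L=V\rtimes Q$ and $\mathbb F=\operatorname{End}_Q(V)$. Fix any $\mathbf a$, and identify its lifts to $L$ with $V^d=V_1\oplus\dots\oplus V_d$. The lifts generating complements to $V$ form an $\mathbb F$-subspace $W\cong Z^1(Q,V)$.

A lift to $L_k$ is a list of $k$ vectors in $V^d$. By considering the quotients by maximal submodules of $V^k$, we see that it generates $L_k$ exactly when these vectors are independent modulo $W$. Hence $\delta=\dim V^d/W$. The automorphisms given by $\mathrm{GL}_\delta(\mathbb F)$ and $Z^1(Q,V)^\delta$ show that $K$ is transitive on the fibre.

If $\mathbb F=\mathbb F_2$, then $\delta\ge2$. For $\dim V\ge3$ this follows from the bound $\dim H^1(Q,V)\le\frac12\dim V$ for faithful irreducible modules [GH]. Otherwise $Q=1$, or $Q=\mathrm{SL}_2(2)$ and $H^1(Q,V)=0$.

**Lemma 3.1.** *Every fibre is connected.*

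*Proof.* The pointwise stabiliser of $W$ in $\mathrm{GL}(V^d)$ is transitive on the fibre. It is generated by the maps
$$t(z,\lambda):v\mapsto v+\lambda(v)z,\qquad 0\ne\lambda\in W^\perp,\quad \lambda(z)\neq-1.$$
Those with $z$ in some $V_i$ act by swaps. Let $J$ be the group they generate, and put $E_\lambda=\{z:t(z,\lambda)\in J\}$. We must show that $E_\lambda$ contains every $z$ with $\lambda(z)\ne-1$.

The map $t(z,\lambda)$ followed by $t(z',\lambda)$ is $t(z+(1+\lambda(z))z',\lambda)$. Hence $E_\lambda$ is closed under changing one coordinate of $z$, subject to $\lambda(z)\ne-1$.

Write $\lambda=\sum\lambda_i$ according to the summands $V_i$. Suppose $|\mathbb F|>2$, and choose $i$ with $\lambda_i\neq0$. Any two choices of the other coordinates have a common admissible $i$th coordinate, so we are done.

Now let $\mathbb F=\mathbb F_2$. Then $E_\lambda$ is a subspace of $\ker\lambda$ whose annihilator lies in the span of the $\lambda_i$. Suppose $E_\lambda\neq\ker\lambda$, and choose such a $\lambda$ with maximal support. Its support splits into non-empty sets $S,S'$ such that $\nu=\sum_{i\in S}\lambda_i$ and $\lambda+\nu$ annihilate $E_\lambda$. Choose $\mu\in W^\perp\setminus\{0,\lambda\}$.

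If $\mu_i\ne\lambda_i$ for some $i\in S'$, choose $z\in V_i$ with $\lambda(z)=1$ and $\mu(z)=0$. Then $t(z,\mu)\in J$ takes $\lambda$ to $\lambda+\mu$ and fixes $\nu$. So $\nu$ annihilates $E_{\lambda+\mu}$, which forces $\mu_j=0$ for all $j\in S$.

The same holds with $S$ and $S'$ interchanged. Therefore, on $S\cup S'$, either $\mu=\lambda$ or $\mu=0$. Adding $\lambda$ to $\mu$ if necessary, assume the latter. The preceding paragraph now shows that $\nu$ annihilates $E_{\lambda+\mu}$. This contradicts maximality of the support. ∎

This proves Proposition A for abelian $N$.

For (1), note that $|Y_j|$ counts the generating completions of $h_j$ in one coset of $V^\delta$. Choosing a random element of that coset amounts to completing fixed independent rows to a square matrix at random. Thus
$$|Y_j|\ge|V|^\delta\prod_{i\ge1}(1-2^{-i})>|V|^\delta/4.$$
Since $Y_j\cap Y_{j+1}=1$ and $|K|\le|V|^{2\delta}$, we get $|Y_jY_{j+1}|>|K|/16$. By Lemma 3.1, $Y_jY_{j+1}$ generates $K$.

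Olson's theorem [Ol] says that if $A\subseteq K$ is non-empty and $B\ni1$ generates $K$, then $AB=K$ or $|AB|\ge|A|+|B|/2$. So (1) holds with $\ell=64$.

## 4. Automorphisms of simple groups

Put $O=\operatorname{Out}T$, and use bars for images in $O$. Call $x\in\operatorname{Aut}T$ *non-split* if $\langle x\rangle\cap T\neq1$.

**Lemma 4.1.** *If $x,x'$ are non-split, then every coset $aT$ in $\operatorname{Aut}T$ contains an element $y$ with $\langle x,y\rangle\ge T$ and $\langle x',y\rangle\ge T$.*

*Proof.* Apply (Q3) in $\langle T,a\rangle$ to non-identity powers of $x,x'$ lying in $T$. The resulting $y$ generates $\langle T,a\rangle/T$. Replace it by a generator of $\langle y\rangle$ in $aT$. ∎

If $O$ is cyclic, put $O_0=1$. Otherwise $T$ is of Lie type, and we use the following description [GLS, §2.5].

Let $\mathbf G$ be the simply connected simple algebraic group of the relevant type over $\overline{\mathbb F}_p$. Let $Z$ be its centre, $\varphi$ its standard $p$-Frobenius, and $\Theta$ its group of standard algebraic graph automorphisms. Form the abstract group
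$$\mathcal A=\mathbf G\rtimes(\langle\varphi\rangle\times\Theta).$$
The *degree* of an element of $\mathcal A$ is its exponent of $\varphi$. For a suitable $F\in\varphi^f\Theta$, with $q=p^f$ and $H=C_{\mathbf G}(F)$, we have
$$T=H/Z(H),\qquad \operatorname{Aut}T=\mathcal N/Z\langle F\rangle,\qquad \mathcal N=\{a\in\mathcal A:[F,a]\in Z\}.$$

Let $\Delta\le O$ be the image of $\mathcal N\cap\mathbf G$, and let $O_0$ be the image of the elements of $\mathcal N$ of degree zero. Then:

- $O$ splits over $\Delta$, and $|\Delta|$ divides $|Z|$.
- $O/O_0$ is cyclic, and $O_0$ is cyclic, dihedral (possibly of order 4), or $S_4$.
- An element of $O_0$ with $\Theta$-part $\tau\neq1$ has order $|\tau|$, except that order 4 can occur in type $D$ when $p$ is odd and $|\tau|=2$.

We also use Steinberg's theorems [St2, 7.5, 8.2]. A semisimple automorphism of $\mathbf G$ stabilises a Borel subgroup and a maximal torus in it. Any algebraic automorphism with that property has a connected reductive centraliser.

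**Lemma 4.2.** *If $\bar x\in O_0$, then $x$ is a power of a non-split element of $xT$.*

*Proof.* We may assume $m=|x|=|\bar x|>1$. It suffices to find $1\neq c\in C_T(x)$ of order prime to $m$, and take $xc$.

Suppose $p\mid m$. Then $x$ is a graph automorphism of order $p\in\{2,3\}$. Its centraliser is given in [AS, §§8, 19] and [GLS, 4.9.2]. For $p=2$ it involves $F_4(q)$ or some $\mathrm{Sp}_{2j}(q)$ with $j\ge1$. For $p=3$ it involves $G_2(q)$ or $\mathrm{SL}_2(q)$. So it is not a $p$-group.

Suppose $p\nmid m$. If $C_{\mathbf G}(x)$ is not a torus, its $F$-fixed points supply $c$ of order $p$. We check that it is not a torus, with one exception.

- If $x$ induces a diagram symmetry of order $m$, take a simple root with an orbit of length $m$. The orbit sum of a root vector is a non-zero nilpotent element of the Lie algebra of $C_{\mathbf G}(x)$.
- If $m=4$ and $x$ induces a symmetry of order 2 in type $D_l$, lift $x$ to $\mathrm O_{2l}$. Both $1$ and $-1$ are eigenvalues of odd multiplicity, so all eigenvalues are fourth roots of unity. As $l\ge4$, one has multiplicity at least 3.
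- If $x$ is inner on $\mathbf G$, suppose the Dynkin diagram contains a path with $m$ nodes. By the pigeonhole principle, some sum of consecutive simple roots on the path takes the value 1 on $x$. This sum is a root.

The remaining case is $T=\mathrm{PSL}_m^\epsilon(q)$, with $m\mid q-\epsilon$, where $x$ is regular and $\bar x$ generates $\Delta$.

If $m=2$, a cyclic torus containing $x$ meets $T$ in a group of odd order $(q\pm1)/2>1$.

If $m\ge3$, then $q>2$. The eigenvalues of a lift of $x$ to $\mathrm{GL}^\epsilon_m(q)$ are the $m$th roots of a scalar $\lambda\in C_{q-\epsilon}$, and its determinant is $(-1)^{m-1}\lambda$. So the order $e$ of $\lambda$ modulo $m$th powers is $m$, or possibly $m/2$ when $m\equiv2\pmod4$. In particular $e\ge3$. The centraliser of the lift is $(C_{q^e-\epsilon^e})^{m/e}$. Zsigmondy's theorem gives a prime dividing $q^e-\epsilon^e$ but not $q-\epsilon$, and an element of that order supplies $c$. ∎

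**Lemma 4.3.** *For each $\tau\in\Theta$ there is a $\mathbf G$-class $\mathcal K_\tau\subseteq\mathbf G\tau$, with connected centralisers, that is invariant under multiplication by $Z$ and conjugation by $\langle\varphi\rangle\times C_\Theta(\tau)$. The order $m_\tau$ of its elements modulo $Z$ can be arranged to satisfy:*

1. *the exponent of $Z$ divides $m_1$;*
2. *$m_\tau>|\tau|$ if $\tau\neq1$;*
3. *$m_\tau>4$ if $p$ is odd, $\tau^2=1$, and $\mathbf G$ is $\mathrm{Spin}_{2l}$ $(l\ge4)$ or $\mathrm{SL}_{2l}$ $(l\ge2)$, except for $\mathrm{SL}_4$ with $\tau=1$.*

*Proof.* Property 1 is automatic: if $g^m\in Z$ and $gz$ is conjugate to $g$, then $z^m=1$. In each construction below, connectedness follows from Steinberg's theorems.

*The default for $\tau=1$.* Semisimple classes are parametrised bijectively by the values of the fundamental characters [St1, §6]. Take the class on which they all vanish. It is invariant because $Z$ scales these values, $\varphi$ raises them to the $p$th power, and $\Theta$ permutes them.

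*The case $\tau\neq1$, $C_Z(\tau)=1$.* Choose a semisimple $t\in C_{\mathbf G}(\tau,\varphi)$ with $t^{|\tau|}\ne1$. This centraliser contains $\mathrm{SL}_2(p)$ or $\mathrm{PGL}_2(p)$, so $t$ of order $p+1$ works unless $p=2$ and $|\tau|=3$. In that case take $t\in G_2(2)$ of order 7. Use the class of $\tau t$, which is $Z$-invariant because $[Z,\tau]=Z$.

Only the cases in property 3 remain, so $p$ is odd.

*The case $\mathrm{SL}_{2l}$, $l\ge3$, $\tau=1$.* If $|Z|>4$, keep the default. Otherwise take the semisimple class whose eigenvalues are the four primitive eighth roots of unity, together with copies of $\{\pm i\}$ if $|Z|=2$, or of $\{\pm1,\pm i\}$ if $|Z|=4$.

*The case $\mathrm{SL}_{2l}$, $\tau\ne1$.* Write elements of $\mathbf G\tau$ as $g\iota$, where $\iota$ induces inverse-transpose. Conjugacy becomes congruence of the matrices $g$. Take all $g\in\mathrm{SL}_{2l}$ that are $\mathrm{GL}_{2l}$-congruent to
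$$I_{2l-2}\oplus\begin{pmatrix}0&1\\ \mu&0\end{pmatrix},\qquad |\mu|=p+1.$$
They form one $\mathbf G$-class, since this form has an isometry of determinant $-1$. The class is invariant because $\mu^p=\mu^{-1}$, and $m_\tau=2(p+1)$.

*The case $\mathrm{Spin}_{2l}$.* Let $x\in\mathrm O_{2l}$ be semisimple, with eigenvalues the four primitive eighth roots of unity, two copies of $\{\pm1\}$ if $\tau=1$ or one copy otherwise, and copies of $\{\pm i\}$. Take the full preimage of its class in $\mathrm{PO}_{2l}$.

Here $x$ is conjugate to $-x$. Its two lifts are also conjugate: for $\tau=1$ because both $1$ and $-1$ are eigenvalues, and for $\tau\neq1$ by an element of $Z$. So the preimage is one class, with $m_\tau=8$. It is invariant under $\varphi$ and $\mathrm O_{2l}$. For $l=4$ and $\tau=1$, the eigenvalues show that it meets $G_2$, so it is also invariant under triality. ∎

The next lemma strengthens the commuting-lifts theorem of [CLN] used in [LN]. Its proof is a form of Shintani descent.

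**Lemma 4.4.** *Every coset $\alpha T$ in $\operatorname{Aut}T$ contains an element $\alpha'$ whose centraliser in $\operatorname{Aut}T$ maps onto $C_O(\bar\alpha)$. If $O$ is non-cyclic, we may also require that some power $\kappa$ of $\alpha'$ is induced by an element of some $\mathcal K_\tau$, with $\kappa=\alpha'$ if $\bar\alpha\in O_0$.*

*Proof.* If $O=\langle\bar\beta\rangle$, take a power of $\beta$. Otherwise let $a\in\mathcal N$ induce $\alpha$, with $a$ of degree zero if $\bar\alpha\in O_0$. Put $z=[F,a]=F^{-1}a^{-1}Fa$ and
$$\mathcal P=\{(F',a')\in\mathbf GF\times\mathbf Ga:[F',a']=z\}.$$
By Lang's theorem, $\mathbf GF$ is one $\mathbf G$-class. Also $(F,a')\in\mathcal P$ exactly when $a'\in Ha$. Hence the $\mathbf G$-orbits on $\mathcal P$ correspond to the $H$-classes in $Ha$.

The moves $(u,v)\mapsto(u,u^{\pm1}v)$ and $(u,v)\mapsto(v^{\pm1}u,v)$ preserve commutators. By Euclid's algorithm, some composite $(w_1,w_2)$ of these moves makes $s=w_1(F,a)$ have positive degree and $w_2(F,a)$ have degree zero. Use no moves if $a$ has degree zero. Say $w_2(F,a)\in\mathbf G\tau$.

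The composite is a $\mathbf G$-equivariant bijection from $\mathcal P$ to the pairs in $\mathbf Gs\times\mathbf G\tau$ with commutator $z$. By Lang's theorem again, the orbits correspond to the $C_{\mathbf G}(s)$-orbits on
$$\{g\in\mathbf G\tau:g=g^sz\}.$$
The map $g\mapsto g^sz$ preserves $\mathcal K_\tau$ and is compatible with the Steinberg endomorphism $s$. Stabilisers in $\mathcal K_\tau$ are connected. By the Lang–Steinberg theorem, its fixed points in $\mathcal K_\tau$ therefore form exactly one orbit. Consequently
$$\mathcal C=\{a'\in Ha:w_2(F,a')\in\mathcal K_\tau\}$$
is a single $H$-class. Let $\alpha'$ be induced by some $a'\in\mathcal C$. Since $F$ acts trivially on $T$, the element $w_2(F,a')$ induces a power of $\alpha'$.

Let $b\in\mathcal N$ map into $C_O(\bar\alpha)$. Comparing degrees gives $(a')^b\in a''Z$ for some $a''\in Ha$. Also $F^b\in FZ$. Hence $w_2(F,a'')\in w_2(F,a')^bZ$.

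This shows first that the $\Theta$-part of $b$ commutes with $\tau$, and then that $a''\in\mathcal C$. So $b$ preserves the $T$-class of $\alpha'$, as required. ∎

## 5. Proposition A for non-abelian socle

Now $N=T_1\times\dots\times T_n\cong T^n$ and $L\le\operatorname{Aut}N$. Put
$$X=\{\gamma\in\operatorname{Aut}N:[L,\gamma]\le N\}.$$
This group acts freely on the set $\Omega(\mathbf a)$ of generating tuples of $L$ over $\mathbf a$. A tuple of $L_k$ over $\mathbf a$ generates $L_k$ exactly when its $k$ projections lie in distinct $X$-orbits of $\Omega(\mathbf a)$ [DVL2, §2]. Hence $\delta=|\Omega(\mathbf a)|/|X|$, and $K=X\wr S_\delta$ is regular on each fibre.

Let $\Omega$ be the set of maps $\hat L\to L$ given by a coordinate projection followed by an element of $X$. We identify $K$ with the group of all permutations of $\Omega$ commuting with $X$. An element of $K$ fixes $h\in\hat L$ exactly when it preserves the function $\omega\mapsto\omega(h)$. Evaluation at any tuple in the fibre identifies $\Omega$ with $\Omega(\mathbf a)$.

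For $\omega,\omega'$ in different $X$-orbits, the *transposition* $(\omega\ \omega')\in K$ interchanges $\omega^x$ and $\omega'^x$ for every $x\in X$, and fixes all other points.

**Lemma 5.1** (compare [LN]). *Proposition A holds for $\mathbf a$ if the following conditions hold.*

- **(C1)** *Any two tuples in $\Omega(\mathbf a)$ are joined by swaps in $\Omega(\mathbf a)$ and $N$-conjugations.*
- **(C2)** *$X$ is generated by $N$ and the elements that centralise $d-1$ entries of some tuple in $\Omega(\mathbf a)$.*

*Proof.* Fix a tuple in the fibre, and use it to identify $\Omega$ with $\Omega(\mathbf a)$. Let $J\le K$ stabilise its class under the moves of Proposition A. Then $J$ contains $N^\delta$ and every automorphism fixing $d-1$ of its entries. We must show $J=K$.

Suppose $\omega,\omega'$ are adjacent. If they lie in different orbits, then $(\omega\ \omega')\in J$. If they lie in the same orbit, then $J$ contains the map $\omega^x\mapsto\omega'^x$ supported on that orbit.

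By (C1), we can choose orbit representatives $\omega_1,\dots,\omega_\delta$ spanning a connected graph. In the corresponding coordinates, $S_\delta\le J$. Put $R=\{x\in X:(x,1,\dots,1)\in J\}$, so $N\le R$.

If $\omega_i$ is adjacent to $\omega_j^x$, then $x\in R$ or $(x,x^{-1},1,\dots,1)\in J$. In either case $x$ normalises $R$. By (C1), these elements $x$ generate $X$ together with $N$, so $R\trianglelefteq X$. Each element in (C2) has a conjugate in $R$. Thus $R=X$ and $J=K$. ∎

### 5.1. The case $n=1$

Here $Q\le O$ and $X/T=C_O(Q)$. We always choose $\mathbf a$ with $\bar a_2\in O_0$.

Condition (C1) then holds. Given two tuples, use Lemma 4.2 to make their second entries non-split. Use Lemma 4.1 to give them a common first entry which, with either second entry, generates a group containing $T$. The other entries can now be changed from one tuple to the other in turn.

For (C2), we use the fact that $d(Q)\le3$, with equality only if $Q$ maps onto $C_2^3$ [DVL1].

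**Case $d>d(Q)$.** Take $\bar a_2=1$. For $\gamma\in X$, choose $\gamma'\in\gamma T$ by Lemma 4.4. Lift $\bar a_2,\dots,\bar a_d$ to $C_L(\gamma')$, with the lift of $\bar a_2$ non-trivial by (Q5). Lemma 4.1 supplies a first entry.

**Case $d=d(Q)=2$.** As $O/O_0$ is cyclic, Euclid's algorithm gives $\mathbf a$ with $1\neq\bar a_2\in O_0$. It suffices to show that Lemma 4.4 gives a non-split lift of $\bar a_1$ or $\bar a_2$. Indeed, such a lift belongs to a pair in $\Omega(\mathbf a)$ by Lemma 4.1, and its centraliser covers $X/T$.

By Lemma 4.3, the lift of $\bar a_2$ has order greater than $|\bar a_2|$, unless possibly $\langle\bar a_2\rangle=\Delta$. In that case, multiply $\bar a_1$ by a power of $\bar a_2$ so that it lies in a complement to $\Delta$. Consider the power $\kappa$ of its lift. If $\tau\ne1$, then $\kappa$ is non-split by Lemma 4.3. If $\tau=1$, then $\bar\kappa\in\Delta\cap\langle\bar a_1\rangle=1$, while $\kappa\neq1$ because $Z\ne1$.

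**Case $d=d(Q)=3$.** The group $Q_0=Q\cap O_0$ maps onto $C_2^2$, so it is dihedral of order divisible by 4. Thus $C_{O_0}(Q_0)$ has exponent 2, $q$ is an odd square, and $T$ is $\mathrm{PSL}_{2l}(q)$ with $l\ge2$ or $\mathrm{P}\Omega^+_{2l}(q)$ with $l\ge4$. Choose $\bar a_2,\bar a_3$ to be involutions generating $Q_0$.

For $\gamma\in X$, take $\gamma'$ and its power $\kappa$ from Lemma 4.4, and put $C=C_L(\gamma')$. If some lift of $\bar a_2$ to $C$ is non-split, then $\gamma'$ is as in (C2), by Lemma 4.1.

Otherwise all these lifts are involutions, so they invert $C\cap T$. As $\kappa^2\in C\cap T$ commutes with $C$, we get $\kappa^4=1$. By Lemma 4.3, this forces $T=\mathrm{PSL}_4(q)$, $\tau=1$ and $|\kappa|=4$. In particular $\kappa\notin T$, since $\kappa$ is not inverted.

For this group, $O=O_0\times\Phi$ with $O_0$ dihedral of order 8 and $\Phi$ cyclic. So it suffices to treat $\bar\gamma\in\Phi$ and $\bar\gamma\in C_{O_0}(Q)$. The argument above handles all of these except the involution of $\Delta$.

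For that element, take $\gamma'$ to be induced by a matrix whose square is a non-square scalar. Its $\mathrm{PGL}_4(q)$-class is invariant under $\operatorname{Aut}T$. This class is a single $T$-class, because the centraliser $\mathrm{GL}_2(q^2)$ of the matrix contains all determinants. So $C$ again covers $Q$. Now $C\cap T$ is non-abelian and cannot be inverted. This proves (C2).

### 5.2. The case $n\ge2$

Let $k^*(T)$ be the number of $\operatorname{Aut}T$-orbits on $T$, and put $\eta=|O|\,k^*(T)$. We need the inequalities
$$|O|\eta\le\tfrac4{15}|T|,\qquad |O|^2\le\tfrac1{15}|T|,\qquad |O|\le\tfrac1{30}|T|.\tag{2}$$
The first implies the others, since $k^*(T)\ge4$ and $|T|\ge60$. The class number of $T$ is at most $|T|^{1/2}$ [GR], so the first holds whenever $|T|\ge15|O|^4$. The order formulae leave six groups, which satisfy it by the following table.

| $T$ | $A_5$ | $\mathrm{PSL}_2(7)$ | $A_6$ | $\mathrm{PSL}_2(8)$ | $\mathrm{PSL}_2(27)$ | $\mathrm{PSL}_3(4)$ |
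|---|---|---|---|---|---|---|
| order of $T$ | 60 | 168 | 360 | 504 | 9828 | 20160 |
| order of $O$ | 2 | 2 | 4 | 3 | 6 | 12 |
| upper bound for $k^*(T)$ | 4 | 6 | 5 | 9 | 16 | 10 |

Suppose an element of $\operatorname{Aut}T$ has $R_c$ square roots in the coset $c\in O$. If $\alpha$ and $\alpha t$ are two of them, then $t^\alpha=t^{-1}$. Hence
$$\sum_cR_c^2\le\sum_{t\in T}|C_{\operatorname{Aut}T}(t)|=\eta|T|.\tag{3}$$

The group $Q$ permutes the $n$ factors transitively. Let $\bar a_2$ have $n-r$ cycles, counting fixed points. We choose $\mathbf a$ so that
$$n<4r.\tag{4}$$
To do this, start with any generating tuple. A random subproduct $\bar a_1^{e_1}\cdots\bar a_d^{e_d}$, with $e_j\in\{0,1\}$, moves each point with probability at least $1/2$. The empty subproduct moves none, so some subproduct moves more than $n/2$ points. Substitute it for one of its factors and reorder.

Lemmas 5.2 and 5.3 apply to every $\mathbf a$ satisfying (4).

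The *Schreier graph* has vertices $1,\dots,n$ and an edge of colour $j$ from $i$ to $i^{\bar a_j}$. A lift $x_j$ of $\bar a_j$ labels each such edge with the isomorphism it induces between the two factors. For a uniform lift, these labels are independent and uniform in cosets of the inner automorphisms.

Call a supplement $H$ to $N$ in $L$ *full* if $N_H(T_1)$ induces all inner automorphisms of $T_1$.

**Lemma 5.2.** *Let $\mathbf x,\mathbf x'$ be lifts of $(\bar a_2,\dots,\bar a_d)$ whose labels differ on at most one edge of each cycle of each $\bar a_j$. For a uniform lift $y$ of $\bar a_1$, the groups $\langle y,\mathbf x\rangle$ and $\langle y,\mathbf x'\rangle$ are both full with probability at least $53/90$.*

*Proof.* Deleting the edges where the labels differ leaves the graph connected. Choose a spanning tree avoiding these edges and containing $r$ edges of colour 2. At least $r+1\ge2$ edges of colour 1 lie outside the tree.

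Condition on all but two of the labels of $y$, these two being outside the tree. Their fundamental cycles at vertex 1 give independent uniform elements of two cosets of $T_1$ in $\operatorname{Aut}T_1$. Both groups induce these elements. Apply (Q4). ∎

Let $H<L$ be a full supplement. The projections of $H\cap N$ to the factors are either all trivial or all onto. In the first case $H$ is a complement.

In the second case, $H\cap N$ is a product of full diagonal subgroups over a $Q$-invariant partition with blocks of size greater than 1. Refine it to a minimal such partition. Projecting $H\cap N$ to the new blocks gives a product $D$ of diagonal subgroups that is normalised by $H$.

Let $\mathcal M$ consist of the full complements and all supplements of the form $N_L(D)$, with $D$ a product of full diagonals over such a minimal partition. Put
$$\beta(x)=\sum_{P\in\mathcal M,\ x\in P}\frac1{|L:P|}.$$
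This bounds the probability that $x$ and a uniform lift of $\bar a_1$ lie in a common proper full supplement.

**Lemma 5.3.** *Every lift $x$ of $\bar a_2$ has $\beta(x)<47/90$. Some lift $x_0$ has $\beta(x_0)\le1/30$.*

*Proof.* **Complements.** A full complement gives a homomorphism from the point stabiliser $Q_1$ to $\operatorname{Aut}T_1$ whose image contains $T_1$. Its $T_1$-class determines the $N$-class of the complement. Indeed, after $N$-conjugation, two complements with conjugate homomorphisms induce the same homomorphism, and the same maps $T_1\to T_i$ along a transversal. They then coincide.

The kernel is the centraliser of a non-abelian chief factor of $Q_1$. Since $O$ is soluble, there are at most $\log_{60}n!\le n^2$ possible kernels, and none if $n\le3$. Each kernel gives at most $|O|$ classes. Each class contributes at most $|C_N(x)|/|N|\le|T|^{-r}$ to $\beta(x)$.

**Diagonals.** There are at most $n-1$ minimal partitions. Fix one, with block size $k$. A subgroup $D$ is described by isomorphisms $\theta_{ij}:T_i\to T_j$ within blocks. Its $N$-class is described by these maps modulo inner automorphisms.

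By minimality, the $Q$-translates of one pair in a block connect every block. So there are at most $|O|$ classes invariant under $L$. Each contributes to $\beta(x)$ the proportion of its members normalised by $x$.

This proportion is a product over the cycles of $x$ on blocks. Consider a cycle of $l$ blocks containing $c$ cycles on points, and put $r_0=kl-c$. There are $|T|^{(k-1)l}$ choices of diagonals on these blocks. An invariant choice is determined by an $x^l$-invariant diagonal on one block $B$.

- Suppose $x^l$ fixes $i\in B$. The diagonal is determined by the $\theta_{ij}$ with one $j$ from each other cycle. This gives at most $|T|^{c-1}$ choices. Since $r_0\ge2(l-1)$, the proportion is at most $|T|^{-r_0/2}$.
- Suppose $x^l$ has no fixed point in $B$ and $k\ge3$. We also specify $\theta_{ij}$ for $j=i^{x^l}$, giving at most $|T|^c$ choices. Since $r_0\ge2l$, the same bound holds.
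- Suppose $k=2$ and $x^l$ interchanges the two factors by maps $u,v$. Invariance of $\theta$ means $(\theta v)^2=uv$. By (3), the proportion is at most $\eta^{1/2}|T|^{-r_0/2}$.

A cycle of $x$ on points gives the last case for at most one partition, because it determines a block. There are at most $r$ non-trivial cycles. Summing over the partitions and using convexity, we obtain
$$\beta(x)\le|O|\,|T|^{-r/2}\bigl(\eta^{r/2}+n-2\bigr)+n^2|O|\,|T|^{-r}.$$

If $r\ge2$, then (2) and (4) bound this by $\frac4{15}+\frac16+\frac{49}{1800}<\frac{47}{90}$. If $r=1$ and $n=3$, the last case does not occur, so $\beta(x)\le|O||T|^{-1/2}\le15^{-1/2}$. If $n=2$, then (3) and Cauchy–Schwarz give
$$\beta(x)\le\frac{\sum_cR_c}{|T|}\le\sqrt{\frac{|O|\eta}{|T|}}\le\sqrt{\frac4{15}}<\frac{47}{90}.$$

Finally, the class of $P$ contributes at most $|L:P|^{-1}$ to the mean of $\beta$. So the mean is at most $|O|/|T|$ if $n=2$, and at most $(n^2+n-1)|O||T|^{-\lceil n/2\rceil}$ otherwise. Both are at most $1/30$. ∎

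We now verify (C1). Conjugate a given tuple by $N$ so that its second entry agrees with $x_0$ except on at most one edge of each cycle. Since
$$\frac{53}{90}>\frac{47}{90}+\frac1{30},$$
some first entry gives a generating tuple both before and after the second entry is replaced by $x_0$. So two swaps make the second entry $x_0$.

The same argument lets us change entries $3,\dots,d$ arbitrarily, one edge label at a time. A final swap adjusts the first entry. This proves (C1).

Lemmas 5.2 and 5.3 also show:

> **(5)** Every lift of $(\bar a_2,\dots,\bar a_d)$ has at least $|N|/15$ completions in $\Omega(\mathbf a)$.

Thus (C2) follows from the next lemma.

**Lemma 5.4.** *For every $n\ge1$ and $\gamma\in X$, some $\gamma'\in\gamma N$ satisfies $C_L(\gamma')N=L$.*

*Proof.* Put $\Lambda=L\langle\gamma\rangle$. Since $\gamma N$ is central in $\Lambda/N$, all cycles of $\gamma$ on the factors have the same length $e$.

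For $\gamma'\in\gamma N$, let $c_i(\gamma')$ be the restriction of $(\gamma')^e$ to $T_i$. The $T_i$-classes of these elements determine the $N$-class of $\gamma'$. For one $i$ in each cycle, $c_i(\gamma')$ can be prescribed freely in its coset.

Lemma 4.4 gives a $T_1$-class $\mathcal C_1\subseteq c_1(\gamma)T_1$ invariant under $N_\Lambda(T_1)$. Transporting it by $\Lambda$ gives well-defined classes $\mathcal C_i\subseteq c_i(\gamma)T_i$. The elements $\gamma'$ with $c_i(\gamma')\in\mathcal C_i$ for all $i$ form a single $N$-class, which is invariant under $L$. Apply the Frattini argument. ∎

This completes the proofs of Proposition A and Theorem 1.

## 6. Proposition B for non-abelian socle

Put $M=|N|$. Asymptotic statements are uniform as $M\to\infty$, and "bounded" means bounded by an absolute constant.

Define $f_j(\omega)=\omega(h_j)$. This maps $\Omega$ into a coset $C_j$ of $N$ in $L$, and $Y_j$ is the group of $X$-equivariant permutations preserving $f_j$. The map $(f_j,f_{j+1})$ identifies $\Omega$ with the generating pairs in $C_j\times C_{j+1}$, which we call *edges*. The *degree* of $v\in C_j$ is $|f_j^{-1}(v)|$.

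**Lemma 6.1.** *There is an absolute $\varepsilon\in(0,1/2)$ such that the following hold for large $M$.*

1. *Every edge has an end of degree at least $\varepsilon M$.*
2. *$|X|\le M^{1.1}$ and $M^{0.9}/2\le\delta\le M$.*
3. *All but $o(M)$ vertices of each $C_j$ are* typical*: they have degree at least $(1-\varepsilon/2)M$ and stabiliser in $X$ of order at most $M^{0.7}$.*
4. *Every coset of $N$ in $X$ contains an element fixing a vertex of positive degree in $C_1$ or $C_2$.*

*Proof.* We first prove 1 and 4. Suppose $n\ge2$. Two permutations generating a transitive group have at most $n+1$ cycles in total, so one of them satisfies (4). Apply (5) and Lemma 5.4.

Suppose $N=T$ is large and of Lie type. By [FGG, Theorem 1.1], any non-identity automorphism and a uniform element of any coset of $T$ generate a group containing $T$ with probability bounded away from zero. This gives 1, and gives 4 by Lemma 5.4 and (Q5).

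Suppose $N=A_t$. One end $x$ of any edge moves $s\ge t/2$ points. Let $y$ be uniform in a coset of $A_t$. The probability that every cycle of $y$ meets the support of $x$ is $s/t$: this is its probability in $S_t$, and the event is invariant under multiplication by permutations of that support.

For uniform $y\in S_t$, the first-return permutation on the support is uniform. With probability $1-o(1)$, it generates a transitive group there together with the fixed-point-free restriction of $x$ [BH]. Also, with probability $1-o(1)$, every transitive group containing $y$ contains $A_t$ [LP]. Both estimates persist in either coset, so $x$ has degree at least $(1/2-o(1))M$. For 4, use Lemma 4.1 and the fact that a transposition centralises non-split elements of both parities.

For 2 and 3, Lucchini and Morini [LM] prove $|\Omega|=(1-o(1))M^2$. Transitivity of $Q$ gives $|X:N|\le n|O|$, which is at most a constant times $\log M$. This proves 2 and the degree assertion in 3.

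By orbit counting, the number of $N$-orbits on $C_j$ is at most the class number of $N$, hence at most $M^{1/2}$. So at most $M^{0.9}$ vertices have stabiliser larger than $M^{0.7}$. ∎

Call $\mathcal S\subseteq K$ *cheap* if there is a bounded $c$ such that, for every $j$ and $g\in K$, some $h\in K$ satisfies
$$g\mathcal Sh\subseteq Y_jY_{j+1}\cdots Y_{j+c}.$$
Singletons are cheap. Subsets of cheap sets, and products of boundedly many cheap sets, are cheap.

Put $\alpha=\varepsilon/10$ and $\theta=\alpha^2/4$.

**Lemma 6.2.** *Take representatives of at most $\theta\delta$ distinct $X$-orbits on $\Omega$, and partition them into blocks of size at most $M^{0.2}$. The subgroup $\mathcal S\le K$ that permutes the representatives within blocks, and fixes all other orbits pointwise, is cheap.*

*Proof.* Conjugates of $\mathcal S$ have the same form, so we may take $g=1$ and renumber so that $j=1$. It suffices to find $y\in Y_1Y_2Y_3Y_4$ taking each block into a single fibre of $f_5$. Then $\mathcal Sy\subseteq yY_5$.

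Let $A$ be the union of the chosen orbits, so $|A|\le\theta M^2$. The *load* of $v\in C_j$ is $|A\cap f_j^{-1}(v)|$. Since $X$ acts freely on $\Omega$, any equivariant injection $A\to\Omega$ preserving $f_j$ extends to an element of $Y_j$. We construct such injections one orbit at a time, replacing $A$ by its image after each stage.

*Spreading.* Call $v\in C_1$ *stuck* if its degree is less than $\varepsilon M$ or its load exceeds $\alpha M$. There are at most $\alpha M/4+o(M)$ stuck vertices. Leave the points of $A$ over them in place.

For each other orbit, take a representative, say over $v$. Assign it an unassigned edge $(v,w)$, where $w\in C_2$ is typical and fewer than $\alpha M/2$ edges assigned in this way end at $w$. At most
$$\alpha M+\alpha M/2+o(M)<\varepsilon M$$
choices are excluded, so this is possible. Extend the assignment equivariantly. This adds at most $M^{0.7}$ assigned edges at any vertex of $C_2$.

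After applying the resulting element of $Y_1$, every load on $C_2$ is at most $\alpha M/2+\alpha M/4+o(M)\le\alpha M$.

Repeat the procedure with $Y_2$. This time only vertices of small degree are stuck. By Lemma 6.1(1), every vertex of $C_3$ with positive load now has degree at least $\varepsilon M$. Its load is at most $\alpha M$.

*Gathering.* Assign each block a typical target in $C_5$, and extend equivariantly. One block adds at most $M^{0.9}$ to the intended load of any vertex. By always choosing a target whose intended load is below $\alpha M/2$, we keep all intended loads at most $\alpha M$.

Consider a representative now over $v\in C_3$, with target $w$. The vertices $v,w$ have at least $\varepsilon M/2>2\alpha M$ common neighbours in $C_4$. Choose one, $u$, such that neither $(v,u)$ nor $(u,w)$ has yet been assigned, and extend equivariantly. The first edges define an element of $Y_3$, and the second edges an element of $Y_4$. This gives $y$. ∎

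Let $\mathcal I\subseteq K$ be the set of products of disjoint transpositions, in the sense of §5, including the identity.

**Lemma 6.3.** *The set $\mathcal I$ is cheap.*

*Proof.* Put $k=\lfloor(\theta\delta)^{1/5}\rfloor$ and $m=k^5\ge\theta\delta/2$. Choose representatives of any $m$ orbits, giving a subgroup $X\wr S_m\le K$.

By König's edge-colouring theorem, any permutation of a product $A\times B$ is a product of three permutations changing only the $A$-, $B$- and $A$-coordinate respectively. This is the factorisation used in Clos–Beneš networks. Iterating it on $\{1,\dots,k\}^5$ writes $S_m$ as a product of nine groups as in Lemma 6.2. So $S_m$ is cheap.

By averaging, there are $b,b'\in X^m$ for which the equation $b_ib'_j=b_{i'}b'_{j'}$ has at most
$$m^4/|X|+m^2\le1.01\,m^4/|X|$$
solutions. By Cauchy–Schwarz, if $i$ and $j$ range over any sets of size at least $0.9m$, the products $b_ib'_j$ cover more than half of $X$.

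Thus every element of $X$ has the form $b_ib'_jb_{i'}b'_{j'}$, with the four indices in any four prescribed sets of size at least $0.9m$. Choosing indices greedily, we see that
$$\mathcal B=\{b^{\sigma_1}(b')^{\sigma_2}b^{\sigma_3}(b')^{\sigma_4}:\sigma_i\in S_m\}$$
contains vectors with arbitrary prescribed entries in any set of at most $m/10$ positions.

The set $\mathcal B^{-1}S_m\mathcal B$ is cheap. It contains every member of $\mathcal I$ supported on at most $m/10$ of the chosen orbits.

Finally, partition all $\delta$ orbits into boundedly many parts of size at most $m/20$. Each member of $\mathcal I$ is a product of commuting members of $\mathcal I$, one supported on each pair of parts. The result follows. ∎

**Lemma 6.4.** *If $\delta\ge3$ and Lemma 6.1(4) holds, then $K=(Y_1\cup Y_2)\mathcal I^{24}$.*

*Proof.* Write $K=X\wr S_\delta$. Every permutation lies in $\mathcal I^2$. So does every vector with entries $x_i,x_i^{-1}$ on disjoint pairs of positions and 1 elsewhere. Using the pairings $\{1,2\},\{3,4\},\dots$ and $\{2,3\},\{4,5\},\dots$, we can write any element of $K$ as $(x,1,\dots,1)z$ with $z\in\mathcal I^6$.

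By Lemma 6.1(4), $Y_1\cup Y_2$ contains a vector $y$ supported in one position, whose entry $x'$ is conjugate to an element of $xN$. Every element of $N$ is a commutator [LOST], so $(x')^{-1}x$ is a product of two commutators in $X$. Also
$$([u,v],1,1)=[(u,u^{-1},1),(v,1,v^{-1})]\in\mathcal I^8.$$
Moving $x'$ to the first position costs two further factors. Hence $y^{-1}(x,1,\dots,1)\in\mathcal I^{18}$. ∎

By Lemma 6.3, $\mathcal I^{24}h\subseteq Y_3\cdots Y_\ell$ for some $h\in K$ and some bounded $\ell$. Lemma 6.4 gives $K=Kh\subseteq Y_1\cdots Y_\ell$, which is (1). This completes the proofs of Proposition B and Theorem 2. ∎

## 7. A direct check for powers of $\mathrm{SL}_2(2^p)$

Let $L=T=\mathrm{SL}_2(q)$, where $q=2^p$ and $p$ is a large prime. We use only the description of $K$ at the start of §5 and Lemma 6.4.

Here $X=\operatorname{Aut}T$, and $\Omega$ is the set of generating pairs of $T$. Let $Y_1,Y_2\le K$ preserve the first and second coordinate respectively. Call the set of pairs with a given first coordinate a *row*.

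The maximal subgroups of $T$ are the Borel subgroups and the dihedral groups of order $2(q\pm1)$. Each $a\ne1$ lies in at most two of the former and at most $q$ of the latter. So its row has $(1-o(1))|T|$ elements. Also $|C_X(a)|\le p(q+1)$, and $|C_T(\gamma)|\le q+1$ for $1\ne\gamma\in X$. Field automorphisms fix $\mathrm{SL}_2(2)$, so Lemma 6.4 applies.

Take a member of $\mathcal I$. Its transpositions within a row lie in $Y_1$. Colour the others greedily with five colours, always choosing a colour whose support so far has fewer than $|T|/3$ points in each of the two rows concerned. Each row excludes at most two colours. At the end, each colour occupies at most $(1/3+o(1))|T|$ points of any row.

Fix a colour. For each of its transpositions $((a,b)\ (a',b'))$ in turn, choose $c$ so that $(a,c)$ and $(a',c)$ are generating pairs in distinct $X$-orbits, neither chosen before. Earlier choices exclude at most $(2/3+o(1))|T|$ values of $c$. Non-generation excludes $o(|T|)$ values, and coincidence of the two orbits excludes at most $p(q+1)^2$. So $c$ exists.

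Some $\rho\in Y_1$ sends every $(a,b)$ and $(a',b')$ to the corresponding $(a,c)$ and $(a',c)$. Some $\sigma\in Y_2$ interchanges each of these new pairs and fixes all other orbits pointwise. The product of the transpositions of this colour is $\rho\sigma\rho^{-1}$.

Hence $\mathcal I\subseteq(Y_1Y_2)^5Y_1$, and Lemma 6.4 gives $K=(Y_1Y_2)^{121}Y_1$. So $\Gamma^+(T^\delta)$ has diameter at most 250 for all large $p$. By (Q1), the same holds for every smaller power of $T$.
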